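\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,textwidth=425pt,textheight=650pt,marginratio=1:1]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{On quasi-analytic spectral multipliers for Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a solvable Lie group with symmetric group algebra whose Laplacian $\Delta$ is not of holomorphic $L^p$-type and has no differentiable functional calculus either. For $p\neq2$ every continuous $L^p$-multiplier of $\Delta$ belongs to Denjoy's quasi-analytic class, so that no non-zero one has compact support. Yet there are multipliers which are nowhere analytic. The regularity of the calculus is determined up to an iterated logarithm. The proofs let exponentially decaying kernels of functions of $\Delta$ act in non-unitary Banach representations.
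\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group with a left Haar measure, and let $X_1,\dots,X_n$ be a basis of its Lie algebra $\g$. Through the left regular representation $\pi_l$, the Laplace element
$$\Delta=-\sum_{j=1}^n X_j^2$$
becomes a non-negative selfadjoint operator on $L^2(G)$. We call a bounded continuous function $m:[0,\infty)\to\C$ an \emph{$L^p$-multiplier} if $m(\Delta)$ is bounded for the $L^p$-norm, and we write $\|m\|_{\M_p}$ for the operator norm. Throughout, $1\le p<\infty$ and $p\neq2$.

If $G$ has polynomial growth, then every compactly supported function with sufficiently many derivatives is a multiplier \cite{dix,hul,alex}. One says that $\Delta$ has a \emph{differentiable calculus}. This remains true for certain Laplacians and sub-Laplacians on solvable groups of exponential growth, among them Iwasawa groups $AN$ \cite{heb1,cghm}, some metabelian groups \cite{heb2} and extensions of stratified groups \cite{mov,mp}.

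At the other extreme, $\Delta$ is of \emph{holomorphic $L^p$-type} if all multipliers vanishing at infinity extend holomorphically to a fixed complex neighborhood of a non-isolated point of the $L^2$-spectrum. This happens for non-compact semisimple groups with finite center \cite{cs,lms}. Christ and M\"uller \cite{cm} found it on a solvable group, and their result was extended to large classes of exponential groups in \cite{lm,hlm}. Holomorphic type can only occur if $L^1(G)$ is not symmetric, that is, if some hermitian element of $L^1(G)$ has non-real spectrum.

These are the two kinds of behavior described in \cite{mue,lm,hlm,mp}, and we know of no earlier example which has been shown to be of neither kind. This leaves the problem whether they are the only ones, and in particular whether symmetry of $L^1(G)$ guarantees a differentiable calculus.

We show that both questions have a negative answer. Let $G$ be the simply connected group whose Lie algebra has a basis $A,X,Y,V,Z,W$ with non-zero brackets
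\begin{equation}\label{brackets}
[A,X]=X,\qquad [A,Y]=-Y,\qquad [X,Y]=[A,V]=Z,
\end{equation}
and let $\Delta$ be the Laplace element for this basis. The algebra $L^1(G)$ is symmetric, see Remark \ref{symm}. Nevertheless, every $L^p$-multiplier $m$ is smooth on $(0,\infty)$ and satisfies
$$\sup_{\lambda\in I}|m^{(k)}(\lambda)|\le C^k\,k!\,(\log k)^k\qquad(k\ge2)$$
on each compact interval $I\subset(0,\infty)$, see Theorem \ref{thm qa}. These inequalities define Denjoy's quasi-analytic class. Thus $m$ is determined by its Taylor series at one point, and it cannot have compact support unless it is zero.

In the opposite direction we study the unitary group generated by the heat operator $e^{-\Delta}$. Theorem \ref{thm growth} states that
$$c\,\frac{t}{\log t}\ \le\ \log\big\|\exp(ite^{-\Delta})\big\|_{L^p\to L^p}\ \le\ C\,\frac{t\log\log t}{\log t}$$
for large $t$. It follows that there are nowhere analytic multipliers, and that the class above is optimal up to the factor $\log\log k$, see Corollary \ref{cor suff}.

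We use a kernel estimate from the work of Gimperlein and Kr\"otz on Sobolev norms \cite{gk}. By the finite propagation speed calculus of \cite{cgt}, suitable functions of $\sqrt\Delta$ have kernels which are integrable against exponential weights, so one and the same kernel acts in Banach representations of exponential growth. We apply this to Gaussians in $\Delta$, which replace the missing cut-off functions, and to the heat kernel. The representations are weighted $L^q$-versions of the generic unitary representations of $G$, and their tensor products with a finite dimensional representation.

The example is motivated as follows. The elements $A,X,Y,Z$ span the Lie algebra of the group in \cite{cm}. Adding $V$ restores symmetry, but in the representation with small central parameter $\tau$ its effect is felt only after a time which is a power of $1/\tau$. Until then, wave packets drift with speed about $1/\log(1/\tau)$ in a direction in which the $L^q$-norm is exponentially weighted. This speed is just large enough for quasi-analyticity. The central element $W$ serves to translate multipliers.

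\section{Convolution kernels on a solvable Lie group}

From now on $G$ is $\R^6$, with points $g=(\theta,x,y,v,z,w)$ and product
$$gg'=(\theta+\theta',\ x+e^{\theta}x',\ y+e^{-\theta}y',\ v+v',\ z+z'+e^{-\theta}xy'+\theta v',\ w+w').$$
The tangent vectors $A,X,Y,V,Z,W$ to the coordinate axes satisfy \eqref{brackets}. Lebesgue measure is left and right invariant. The letters $c,C$ denote positive constants which may change from line to line.

We shall use the finite dimensional representation
$$\varrho_0(g)=\begin{pmatrix}1&e^{-\theta}x&\theta&z\\0&e^{-\theta}&0&y\\0&0&1&v\\0&0&0&1\end{pmatrix}\oplus\big(e^{\theta}\big)\oplus\begin{pmatrix}1&w\\0&1\end{pmatrix}.$$
Note that $\|\varrho_0(g)\|\ge e^{|\theta|}$ and that $\|\varrho_0(g)\|^2$ dominates the modulus of each coordinate. Hence $\varrho:=\varrho_0^{\otimes8}$ satisfies
\begin{equation}\label{rho}
\int_G\|\varrho(g)\|^{-2}\,dg<\infty .
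\end{equation}
It is upper triangular, with diagonal entries of the form $e^{a\theta}$, $|a|\le8$.

Let $d(g)$ be the distance from $g$ to the identity for the left invariant metric which makes our basis orthonormal. Inversion on $G$ carries $\Delta$ to the Laplace--Beltrami operator of this metric. Let $\mathcal F$ be the Fr\'echet space of even entire functions $f$ such that, for each $k\in\mathbb N$, the function $(1+|\zeta|)^kf(\zeta)$ is bounded on the set $|\operatorname{Im}\zeta|<\max(k,|\operatorname{Re}\zeta|/4)$. The following is a special case of \cite[Theorem 2.3]{gk}, which is based on \cite{cgt}.

\begin{thm}\label{kernel}
For $f\in\mathcal F$ one has $f(\sqrt\Delta)=\pi_l(\kappa_f)$, where $\kappa_f$ is a continuous function which lies in $L^1(G,e^{Rd(g)}dg)$ for every $R>0$.
\end{thm}

By the closed graph theorem, $f\mapsto\kappa_f$ is continuous from $\mathcal F$ to $L^1(G)$.

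\begin{cor}\label{gauss}
Let $J\subset\R$ be compact. There is a $C_0>0$ such that
$$\big\|(\lambda-b)^je^{-n(\lambda-b)^2}\big\|_{\M_q}\le e^{C_0n}$$
for all $b\in J$, $j\in\{0,1\}$, $1\le q<\infty$ and real $n\ge1$.
\end{cor}

\begin{proof}
For $1\le n\le2$ the functions $(\zeta^2-b)^je^{-n(\zeta^2-b)^2}$ form a bounded subset of $\mathcal F$. The general case follows by taking products.
\end{proof}

Let $h_s$ be the heat kernel, a probability density on $G$. For a unitary representation $\pi$ we write $\pi(\Delta)$ for the closure of $d\pi(\Delta)$. It is selfadjoint, and $e^{-s\pi(\Delta)}=\pi(h_s)$, see \cite{nel}. Put $h=h_1$. This function is positive definite, hence bounded. Since $\|\varrho_0(g)\|\le Ce^{Cd(g)}$ by \cite[Lemma 2.1]{gk}, Theorem \ref{kernel} shows that the entries of $\varrho h$ lie in $L^1(G)\cap L^2(G)$. The measures
$$e_t:=\delta+\sum_{k\ge1}\frac{(it)^k}{k!}\,h^{*k}$$
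satisfy $\pi_l(e_t)=\exp(ite^{-\Delta})$. As $\|\varrho_0\|$ is submultiplicative, we have
\begin{equation}\label{crude}
\|e_t\|_1\le e^{t},\qquad\int_G\|\varrho_0\|^2\,d|e_t|\le e^{C_1t}\qquad(t\ge0)
\end{equation}
for some $C_1>0$. Here $\|\cdot\|_1$ is the total variation.

\begin{rem}\label{symm}
By Poguntke's theorem \cite{pog}, the group algebra of an exponential Lie group is symmetric if and only if each $\ell\in\g^*$ vanishes on the intersection of the descending central series of $\mathfrak m=\g(\ell)+[\g,\g]$, where $\g(\ell)$ is the stabilizer of $\ell$. Our group has this property. If $\g(\ell)$ lies in the span of $X,Y,V,Z,W$, then $\mathfrak m$ is nilpotent. Otherwise $\g(\ell)$ contains an element with non-zero $A$-component. Its bracket with $V$ gives $\ell(Z)=0$, and then its brackets with $X$ and $Y$ show that $\ell$ vanishes on $[\g,\g]$.

In particular, the kernel $\int_0^\infty e^{-s}h_s\,ds$ of $(1+\Delta)^{-1}$ has real spectrum in $L^1(G)$, so $\Delta$ has real spectrum on every $L^p(G)$. This remark is not used in the proofs.
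\end{rem}

\section{A family of Banach representations}

Fix $q\in(2,\infty)$ between $p$ and its conjugate exponent, and put $\nu=\frac12-\frac1q$. As $\Delta$ is real and symmetric, duality and interpolation give $\|m\|_{\M_q}\le\|m\|_{\M_p}=\|\overline m\|_{\M_p}$. In this section $\|\cdot\|$ denotes an $L^2$-norm.

\subsection{Transference}
For $\tau,\sigma\in\R$ we define a unitary representation of $G$ on $L^2(\R^2)$ by
\begin{equation}\label{rep}
\pi_{\tau,\sigma}(g)f(u,\eta)=e^{i\sigma w+i\tau(z+vu-x(\eta+y))}\,e^{\theta/2}f\big(u+\theta,e^{\theta}(\eta+y)\big).
\end{equation}
Then $\pi_{\tau,\sigma}(\Delta)=L_\tau+\sigma^2$, where
\begin{equation}\label{Ltau}
L_\tau=-\big(\partial_u+\eta\partial_\eta+\tfrac12\big)^2-\partial_\eta^2+\tau^2(1+u^2+\eta^2).
\end{equation}
The space $C_c^\infty(\R^2)$ is a dense invariant space of smooth vectors, hence a core for $L_\tau$, see \cite{pou}.

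A change of variables shows that \eqref{rep} is also isometric for the norms
$$N(f):=\|e^{\nu u}f\|_{L^q(\R^2)},\qquad N'(f):=\|e^{-\nu u}f\|_{L^{q'}(\R^2)},$$
where $q'$ is conjugate to $q$. For a bounded continuous function $M$ on $[0,\infty)$, let $\|M\|_*\in[0,\infty]$ be the least constant such that
$$N(M(L_\tau)f)\le\|M\|_*\,N(f)$$
for all $\tau>0$ and all $f\in L^2(\R^2)$ with $N(f)<\infty$. It is subadditive and submultiplicative in $M$. The next lemma is a form of the transference principle of \cite{cw}.

\begin{lem}\label{transfer}
Let $m$ be an $L^q$-multiplier which has a limit at infinity. Then $\|m(\cdot+b)\|_*\le\|m\|_{\M_q}$ for all $b\ge0$.
\end{lem}

\begin{proof}
Let $\pi=\pi_{\tau,\sigma}$ with $\sigma^2=b$, let $f$ be as above and let $f'\in C_c(\R^2)$. Since $G$ is amenable, there is a F\o lner sequence of compact sets $U_n\subset G$. Define $F_n\in L^2(G\times\R^2)$ by $F_n(g,\cdot)=\one_{U_n}(g)\pi(g^{-1})f$, define $F_n'$ in the same way from $f'$, and put
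$$\Phi_n(m)=|U_n|^{-1}\big\la(m(\Delta)\otimes1)F_n,F_n'\big\ra .$$
For $m(\lambda)=e^{-s\lambda}$ we have
$$\Phi_n(m)=\int_Gh_s(g)\,\frac{|gU_n\cap U_n|}{|U_n|}\,\la\pi(g)f,f'\ra\,dg\ \longrightarrow\ \la m(L_\tau+b)f,f'\ra .$$
The same limit relation holds for constant $m$. Since $|\Phi_n(m)|\le\sup|m|\,\|f\|\,\|f'\|$, the Stone--Weierstrass theorem extends it to all continuous $m$ with a limit at infinity.

On the other hand, apply the $L^q$-bound for $m(\Delta)$ for each fixed $(u,\eta)$, and then H\"older's inequality in $(u,\eta)$ with the weights $e^{\pm\nu u}$. As $\pi$ preserves $N$ and $N'$, this gives $|\Phi_n(m)|\le\|m\|_{\M_q}N(f)N'(f')$. The lemma follows by duality.
\end{proof}

\subsection{Separation of variables}
We introduce coordinates $(s,r)\in\R^2$ by
$$\eta=\sinh r,\qquad u=s+\log\cosh r,$$
and identify $f(u,\eta)$ with $F(s,r)=(\cosh r)^{1/2}f(u,\eta)$. Since $du\,d\eta=\cosh r\,ds\,dr$ and $\nu q=\frac q2-1$, this identification is unitary and
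\begin{equation}\label{norm}
N(f)=\|e^{\nu s}F\|_{L^q(ds\,dr)} .
\end{equation}
The operators $\partial_u+\eta\partial_\eta+\frac12$ and $\partial_\eta$ become
$$\tanh r\,\partial_r+\sech^2r\,\big(\partial_s+\tfrac12\big)\quad\text{and}\quad\sech r\,\partial_r-\sech r\tanh r\,\big(\partial_s+\tfrac12\big).$$
This pair arises from $\partial_r$ and $\sech r\,(\partial_s+\frac12)$ by a pointwise orthogonal transformation. Comparing quadratic forms, we find
$$L_\tau=K+\tau^2(1+u^2),\qquad K=-\partial_r^2+\sech^2r\,\big(\tfrac14-\partial_s^2\big)+\tau^2\sinh^2r .$$
After a Fourier transformation in $s$, the operator $K$ is the direct integral of the Schr\"odinger operators
$$K_\mu=-\partial_r^2+\big(\mu^2+\tfrac14\big)\sech^2r+\tau^2\sinh^2r\qquad(\mu\in\R)$$
on $L^2(\R)$. This defines $K$ as a selfadjoint operator.

\begin{lem}\label{ode}
Let $\beta>0$. For all sufficiently small $\tau>0$ the operator $K_1$ has an eigenvalue $E\in[\beta/2,\beta]$. Moreover, with $\Lambda=\log(1/\tau)$ and $C$ depending only on $\beta$,
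$$\|\phi\|\le C\Lambda^{1/2}\,\|(\sech r)\,\phi\|+C\Lambda\,\|(K_1-E)\phi\|\qquad(\phi\in\operatorname{dom}K_1).$$
\end{lem}

\begin{proof}
Let $\V$ be the potential of $K_1$. It tends to infinity, so the spectrum is discrete. On $[\Lambda/3,2\Lambda/3]$ we have $\V=O(\tau^{2/3})$. Hence, for $0\ne\chi\in C_c^\infty(\frac13,\frac23)$, the function $\chi(r/\Lambda)e^{ir\sqrt{3\beta/4}}$ is an approximate eigenfunction for the value $3\beta/4$ with relative error $O(1/\Lambda)$. This gives $E$.

Choose $a>0$, depending only on $\beta$, such that $\V\ge4(\beta+1)$ outside $J=[-\Lambda-a,\Lambda+a]$. Then $\int_J\V\le C$. Put $\gamma=(K_1-E)\phi$ and $\mathcal E=(|\phi'|^2+E|\phi|^2)^{1/2}$. From $\phi''=(\V-E)\phi-\gamma$ we obtain $|\mathcal E'|\le E^{-1/2}\V\mathcal E+|\gamma|$, and also
$$\min_{[-1,1]}\mathcal E\le C\big(\|\phi\|_{L^2(-1,1)}+\|\phi''\|_{L^2(-1,1)}\big)\le C\big(\|(\sech r)\,\phi\|+\|\gamma\|\big).$$
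Gronwall's inequality yields
$$\max_J|\phi|\le C\big(\|(\sech r)\,\phi\|+\Lambda^{1/2}\|\gamma\|\big).$$
This bounds $\|\phi\|_{L^2(J)}$ as required. Finally,
$$4(\beta+1)\|\phi\|^2_{L^2(\R\setminus J)}\le\la K_1\phi,\phi\ra\le(\beta+1)\|\phi\|^2+\|\gamma\|^2,$$
so the contribution of $\R\setminus J$ can be absorbed.
\end{proof}

\subsection{Wave packets}
The following proposition is the source of all our lower bounds. It says that a function which is close to $be^{-it\lambda}$ near a certain energy has large norm.

\begin{pro}\label{packet}
Let $\beta>0$. There are $c,T_0>0$ such that for every $T\ge T_0$ there exists $E\in[\beta/2,\beta]$ with the following property. Suppose that $t\in[T/2,T]$, $b\in\C$, $\eps\ge0$, and that $M$ is a bounded continuous function with
\begin{equation}\label{close}
|M(\lambda)-be^{-it\lambda}|\le|b|\sqrt T\,|\lambda-E|+\eps\qquad(\lambda\ge0).
\end{equation}
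Then
$$|b|\le T\eps+e^{-cT/\log T}\,\|M\|_* .$$
\end{pro}

\begin{proof}
Put $\tau=T^{-2}$ and $\omega=T^{3/4}$. Let $E$ be as in Lemma \ref{ode}, with normalized eigenfunction $\psi$. Then $\|\psi'\|^2\le\beta$, so $\sup|\psi|\le C$. Fix $\chi\in C_c^\infty(-1,0)$ with $\|\chi\|=1$, and define
$$F_0(s,r)=\omega^{-1/2}\chi(s/\omega)e^{is}\psi(r),\qquad F_t=e^{-itK}F_0\quad(0\le t\le T).$$
Since $s\le0$ on the support of $F_0$, formula \eqref{norm} gives $N(F_0)\le C$. The unitary Fourier transform of $F_t$ in $s$ is
$$\widehat F_t(\mu)=\omega^{1/2}\,\widehat\chi(\omega(\mu-1))\,\phi_{t,\mu},\qquad\phi_{t,\mu}=e^{-itK_\mu}\psi .$$

We first compare the evolutions under $K$ and $L_\tau$. Since $K_\mu-K_1=(\mu^2-1)\sech^2r$ is bounded, Duhamel's formula gives $\|\partial_\mu^je^{-itK_\mu}\|\le C(T(1+|\mu|))^j$ for $j=1,2$. Also $\|(K-E)F_0\|\le C/\omega$, and therefore $\la KF_t,F_t\ra\le C$. Consequently
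\begin{equation}\label{moments}
\|sF_t\|\le CT,\qquad\|s^2F_t\|\le CT^2,\qquad\|(\sinh r)F_t\|\le CT^2 .
\end{equation}
As $1+u^2\le C(1+s^2+|\sinh r|)$, it follows that $\|\tau^2(1+u^2)F_t\|\le CT^{-2}$. Because $C_c^\infty(\R^2)$ is a core for $L_\tau$, we conclude that $F_t\in\operatorname{dom}L_\tau$. We obtain, with another use of Duhamel's formula,
\begin{equation}\label{compare}
\|(L_\tau-E)F_0\|\le C/\omega,\qquad\|e^{-itL_\tau}F_0-F_t\|\le C/T .
\end{equation}

Next we show that $F_t$ moves. Multiplication by $s$ corresponds to $i\partial_\mu$, and $\partial_\mu K_\mu=2\mu\sech^2r$. Hence
\begin{equation}\label{speed}
\frac d{dt}\la sF_t,F_t\ra=\int_\R2\mu\,\omega\,|\widehat\chi(\omega(\mu-1))|^2\,\|(\sech r)\,\phi_{t,\mu}\|^2\,d\mu .
\end{equation}
We have $\|(K_\mu-E)\phi_{t,\mu}\|=\|(K_\mu-E)\psi\|\le|\mu^2-1|$, and thus $\|(K_1-E)\phi_{t,\mu}\|\le2|\mu^2-1|$. For $|\mu-1|\le\omega^{-1/2}$ and large $T$, Lemma \ref{ode} therefore yields
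$$\|(\sech r)\,\phi_{t,\mu}\|^2\ge c/\log T .$$
The remaining $\mu$ contribute $O(1/\omega)$ to \eqref{speed} and to $\|\widehat F_t\|^2=1$. So \eqref{speed} is at least $c/\log T$.

Now let $t\in[T/2,T]$. Since $\la sF_0,F_0\ra\ge-\omega$, we get $\la sF_t,F_t\ra\ge2\ell$, where $\ell=c'T/\log T$ for some $c'>0$. Then
$$2\ell\le\ell+\|sF_t\|\,\|\one_{\{s\ge\ell\}}F_t\|,$$
so that $\|\one_{\{s\ge\ell\}}F_t\|\ge c/\log T$. By \eqref{moments}, the part of $F_t$ where $s>T^2$ or $|r|>T$ has norm $O(1/T)$. With $Q=[\ell,T^2]\times[-T,T]$ we deduce from \eqref{compare} that
$$\|\one_Q\,e^{-itL_\tau}F_0\|\ge c/\log T .$$

On the other hand, H\"older's inequality and \eqref{norm} give
$$\|\one_QM(L_\tau)F_0\|\le|Q|^{\nu}e^{-\nu\ell}N(M(L_\tau)F_0)\le CT^{3/2}e^{-\nu\ell}\|M\|_* .$$
By \eqref{close}, \eqref{compare} and the spectral theorem,
$$\|M(L_\tau)F_0-be^{-itL_\tau}F_0\|\le C|b|T^{-1/4}+\eps .$$
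Together these estimates show that
$$|b|\big(c/\log T-CT^{-1/4}\big)\le\eps+CT^{3/2}e^{-\nu\ell}\|M\|_*,$$
which implies the assertion for large $T$.
\end{proof}

\section{Regularity of multipliers}

Let $m$ be an $L^p$-multiplier. We begin with a bound for its Fourier transform against a Gaussian window.

\begin{lem}\label{fbi}
Let $I\subset(0,\infty)$ be a compact interval. There are $\eps_0,\delta_0,t_0,C>0$ such that
$$\Big|\int_0^\infty m(\lambda)(\lambda-\lambda_1)^je^{-n(\lambda-\lambda_1)^2}e^{it\lambda}\,d\lambda\Big|\le C|t|\,e^{-\delta_0n}$$
whenever $\lambda_1\in I$, $j\in\{0,1\}$, $|t|\ge t_0$ and $1\le n\le\eps_0|t|/\log|t|$.
\end{lem}

\begin{proof}
Passing to $\overline m$ if necessary, we may assume $t>0$. Let $\beta=\frac13\min I$ and $R=\beta+\max I$, and take $E$ from Proposition \ref{packet} with $T=t$. Put
$$m_1(\lambda)=m(\lambda)(\lambda-\lambda_1)^je^{-n(\lambda-\lambda_1)^2},\qquad b=\int_0^\infty m_1(\lambda)e^{it\lambda}\,d\lambda,$$
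and
\begin{align*}
M(\lambda)&=e^{-n(\lambda-E)^2}\int_0^Rm_1(\lambda+a)e^{ita}\,da\\
&=e^{-n(\lambda-E)^2}e^{-it\lambda}\int_\lambda^{\lambda+R}m_1(a)e^{ita}\,da .
\end{align*}
The first expression, Corollary \ref{gauss} and Lemma \ref{transfer} show that $\|M\|_*\le Ce^{2C_0n}$.

We use the second expression to verify \eqref{close}. If $\lambda\le2\beta$, then $[\lambda,\lambda+R]$ contains $[\lambda_1-\beta,\lambda_1+\beta]$, so the last integral differs from $b$ by at most $Ce^{-n\beta^2/2}$. If $\lambda\ge2\beta$, then $e^{-n(\lambda-E)^2}\le e^{-n\beta^2}$, while $b$ and the last integral are bounded by $C$. With $\delta_0=\beta^2/2$ we thus have
$$\big|M(\lambda)-be^{-n(\lambda-E)^2}e^{-it\lambda}\big|\le Ce^{-\delta_0n}\qquad(\lambda\ge0).$$
Moreover $1-e^{-n(\lambda-E)^2}\le\sqrt n\,|\lambda-E|$, and $n\le t$ if $\eps_0\le1$ and $t\ge3$. Proposition \ref{packet} now gives
$$|b|\le Cte^{-\delta_0n}+Ce^{2C_0n-ct/\log t}.$$
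It remains to choose $\eps_0\le c/(2C_0+\delta_0)$.
\end{proof}

\begin{thm}\label{thm qa}
Let $1\le p<\infty$, $p\ne2$, and let $m$ be an $L^p$-multiplier of $\Delta$. Then $m$ is smooth on $(0,\infty)$, and for every compact interval $I_0\subset(0,\infty)$ there is a $C>0$ such that
$$\sup_{I_0}|m^{(k)}|\le C^k\,k!\,(\log k)^k\qquad(k\ge2).$$
\end{thm}

\begin{proof}
By Leibniz' rule it suffices to treat the multiplier $e^{-\lambda}m(\lambda)$. So we may assume that $m$, extended by zero, lies in $L^2(\R)$. Choose a compact interval $I\subset(0,\infty)$ which contains $I_0$ in its interior, and take $\eps_0,\delta_0$ from Lemma \ref{fbi}. Put
$$\la t\ra=(9+t^2)^{1/2},\qquad n(t)=1+\frac{\eps_0\la t\ra}{2\log\la t\ra}.$$
The function $n$ is even and has bounded derivative. We adapt the usual inversion formula for the Fourier--Bros--Iagolnitzer transform to this window. Define the entire functions
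$$\Gamma_t(\zeta)=\int_\R m(\lambda)\big(1+in'(t)(\lambda-\zeta)\big)e^{it(\lambda-\zeta)-n(t)(\lambda-\zeta)^2}\,d\lambda .$$
For real $a\neq0$ we have
$$\frac1{2\pi}\int_{-T}^T\big(1+in'(t)a\big)e^{ita-n(t)a^2}\,dt=\frac{\sin Ta}{\pi a}\,e^{-n(T)a^2},$$
because the integrand is the $t$-derivative of $(ia)^{-1}e^{ita-n(t)a^2}$. The Fourier transform of the right hand side is the convolution of $\one_{[-T,T]}$ with a Gaussian density of variance $2n(T)$. It tends boundedly to $1$ as $T\to\infty$. Hence
\begin{equation}\label{invert}
m=\lim_{T\to\infty}\frac1{2\pi}\int_{-T}^T\Gamma_t\,dt\qquad\text{in }L^2(\R).
\end{equation}

Let $\zeta=\lambda_1+i\xi$ with $\lambda_1\in I$ and $|\xi|\le1$, and write $n=n(t)$. The exponent in the definition of $\Gamma_t(\zeta)$ equals
$$t\xi+n\xi^2+i(t+2n\xi)(\lambda-\lambda_1)-n(\lambda-\lambda_1)^2 .$$
For large $|t|$, Lemma \ref{fbi} applies at the frequency $t+2n\xi=t(1+o(1))$ and gives
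$$|\Gamma_t(\zeta)|\le C|t|\,e^{|t\xi|+n\xi^2-\delta_0n}.$$
Thus, if $c_1>0$ is small enough, we have for all $t\in\R$
$$|\Gamma_t(\zeta)|\le Ce^{-c\la t\ra/\log\la t\ra}\qquad\big(\operatorname{Re}\zeta\in I,\ |\operatorname{Im}\zeta|\le c_1/\log\la t\ra\big).$$
By Cauchy's inequalities we may differentiate \eqref{invert} under the integral sign near $I_0$, and
$$\sup_{I_0}|m^{(k)}|\le C^{k+1}k!\int_\R(\log\la t\ra)^k\,e^{-c\la t\ra/\log\la t\ra}\,dt .$$
Let $k\ge2$. The range $\la t\ra\le k^3$ contributes at most $C(3\log k)^k$ to the integral. In the remaining range $(\log\la t\ra)^k\le\exp(\la t\ra^{1/3}\log\log\la t\ra)$, so its contribution is bounded independently of $k$.
\end{proof}

Since $\sum_{k\ge2}(k\log k)^{-1}=\infty$, the Denjoy--Carleman theorem \cite[Theorem 1.3.8]{hor} yields:

\begin{cor}\label{cor qa}
An $L^p$-multiplier of $\Delta$ which vanishes to infinite order at a point of $(0,\infty)$ is zero. In particular, there is no non-zero multiplier with compact support, and $\Delta$ has no differentiable calculus.
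\end{cor}

\begin{rem}
The corollary shows that Bochner--Riesz means of arbitrarily high order are unbounded on $L^p(G)$. It also shows that the commutative subalgebra of $L^1(G)$ generated by the heat kernels, introduced in \cite{hul}, is not regular, although $L^1(G)$ is symmetric.
\end{rem}

\section{Existence of non-analytic multipliers}

Following Dixmier \cite{dix}, we construct multipliers from a bound for $\|e_t\|_1$. We treat separately the central frequencies $\tau$ which are zero, small and large. Fix a Schwartz function $\phi$ on $\R$ such that $\tau\mapsto\int\phi(z)e^{i\tau z}dz$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. We regard $\phi_\eps(z)=\eps\phi(\eps z)$ as a measure on the central subgroup $\exp(\R Z)$.

\subsection{The metabelian quotient}
Let $\bar G=G/\exp(\R Z)$, with coordinates $\theta$ and $n=(x,y,v,w)\in\R^4$. A bar denotes the image of a measure in $\bar G$. Polynomial bounds of the following kind on metabelian groups are due to Hebisch \cite{heb2}. We include a proof for the case we need.

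\begin{lem}\label{quot}
$\|\bar e_t\|_1\le Ct^{14}$ for $t\ge1$.
\end{lem}

\begin{proof}
For $\xi\in\R^4$ let $\xi(u)=(e^u\xi_1,e^{-u}\xi_2,\xi_3,\xi_4)$. The formula $f\mapsto e^{i\xi(u)\cdot n}f(u+\theta)$ defines a unitary representation of $\bar G$ on $L^2(\R)$. In it $\bar h$ acts as the selfadjoint operator $H_\xi=\exp(\partial_u^2-|\xi(u)|^2)$, which has a real symmetric kernel. Let $\kappa=\bar e_t-\delta=i\int_0^t\bar h*\bar e_{t'}\,dt'$. This function lies in $L^1\cap L^2$. Its Fourier transform in $n$ is the kernel of $e^{itH_\xi}-1$ with one variable equal to $0$:
\begin{equation}\label{row}
\widehat\kappa(\cdot,\xi)=i\int_0^te^{it'H_\xi}\,H_\xi(\cdot,0)\,dt' .
\end{equation}

Let $\theta_s$ be Brownian motion with generator $\partial^2$, and let $\theta^*=\max_{0\le s\le1}|\theta_s|$. The Feynman--Kac formula reads
$$H_\xi f(u)=\E\big[e^{-S}f(u+\theta_1)\big],\qquad S=\int_0^1|\xi(u+\theta_s)|^2\,ds .$$
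Write $D^\alpha=\prod_i(\xi_i\partial_{\xi_i})^{\alpha_i}$. Since $S$ is a positive combination of the $\xi_i^2$, we have $|D^\alpha e^{-S}|\le C_\alpha e^{-S/2}$. Hence $\|D^\alpha H_\xi\|\le C_\alpha$, and Duhamel's formula gives $\|D^\alpha e^{it'H_\xi}\|\le C_\alpha t^{|\alpha|}$ for $0\le t'\le t$. For $u=0$ we have $S\ge|\xi|^2e^{-2\theta^*}$, so $e^{-S/2}\le Ce^{\theta^*}(1+|\xi|)^{-1}$. The Cauchy--Schwarz inequality for $\E$ then shows that $\|D^\alpha H_\xi(\cdot,0)\|_2\le C_\alpha(1+|\xi|)^{-1}$. By \eqref{row},
$$\|D^\alpha\widehat\kappa(\cdot,\xi)\|_{L^2(\R)}\le C_\alpha\,t^{|\alpha|+1}(1+|\xi|)^{-1}.$$

Decompose $\kappa=\sum_{j\in\Z^4}\kappa_j$ by a smooth dyadic partition of unity in each $\xi_i$, so that $|\xi_i|\asymp2^{j_i}$ on the support of $\widehat\kappa_j$. Integrating by parts twice in each variable, we obtain
$$\|\kappa_j(\cdot,n)\|_{L^2(\R)}\le Ct^9\prod_{i=1}^4\frac{2^{j_i}\min(1,2^{-j_i/4})}{1+4^{j_i}n_i^2}.$$
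By \eqref{crude}, the mass of $\kappa$ outside the box $|\theta|\le C_1t$, $|n_i|\le e^{C_1t}$ is at most $1$. Its mass in the box is at most
$$Ct^{1/2}\,t^9\Big(\sum_{j\in\Z}\min(1,2^{-j/4})\min(1,2^je^{C_1t})\Big)^4\le Ct^{14}.\qedhere$$
\end{proof}

\subsection{Small central frequencies}

\begin{lem}\label{small}
Let $t$ be large and $\eps=t^{-1/5}$. Then
$$\|e_t*\phi_{\eps}\|_1\le\exp\Big(C\,\frac{t\log\log t}{\log t}\Big).$$
\end{lem}

\begin{proof}
Translating $\phi_{2\eps}$ by $z$ changes it by at most $C\eps|z|$ in $L^1(\R)$. Therefore every finite measure $\mu$ on $G$ satisfies
$$\|\mu*\phi_{2\eps}\|_1\le C\|\bar\mu\|_1+C\eps\int_G|z|\,d|\mu| .$$
Put $T=C_1^{-1}\log(1/\eps)$. By \eqref{crude} and Lemma \ref{quot} we get $\|e_T*\phi_{2\eps}\|_1\le CT^{14}$. Write $t=jT+t'$ with $j\in\mathbb N$ and $0\le t'<T$. The measures $\phi_\eps,\phi_{2\eps}$ are central and $\phi_{2\eps}*\phi_\eps=\phi_\eps$. Hence
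$$e_t*\phi_\eps=e_{t'}*(e_T*\phi_{2\eps})^{*j}*\phi_\eps .$$
The norm of the right hand side is at most $Ce^T(CT^{14})^{t/T}$, and $T$ is a constant multiple of $\log t$.
\end{proof}

\subsection{Large central frequencies}
Here the term $\tau^2u^2$ in \eqref{Ltau} stops the drift.

\begin{lem}\label{twist}
Let $t\ge1$, $|\tau|\ge t^{-1/5}$, $\sigma\in\R$ and $|a|\le8$. Then
$$\big\|\exp\big(it'\,\pi_{\tau,\sigma}(e^{a\theta}h)\big)\big\|\le Ce^{16\sqrt t}\qquad(0\le t'\le t),$$
with an absolute constant $C$.
\end{lem}

\begin{proof}
Put $\pi=\pi_{\tau,\sigma}$, $R=\sqrt t$ and $\varphi(u)=\max(-R,\min(u,R))$. We compare
$$S_0=e^{-a\varphi}\pi(h)e^{a\varphi}\qquad\text{and}\qquad S_1=\pi(e^{a\theta}h).$$
As $\pi(h)$ is selfadjoint, $\|e^{it'S_0}\|\le e^{16R}$.

By \eqref{Ltau}, the operator $\pi(\Delta)$ is the sum of $\pi_{0,0}(\Delta)$ and a potential $\V\ge\tau^2u^2$. Let $g_s$ be the Brownian motion on $G$ with laws $h_s$. Its first coordinate $\theta_s$ is a Brownian motion on $\R$, and we define $\theta^*$ as before. By the Feynman--Kac formula,
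$$\pi(h)f=\E\big[e^{-S}\,\pi_{0,0}(g_1)f\big],$$
where $S(u,\eta)$ is the integral of $\V$ along the path starting at $(u,\eta)$. In particular $S\ge\tau^2\int_0^1(u+\theta_s)^2ds$. In view of \eqref{rep},
$$(S_1-S_0)f=\E\Big[\big(e^{a\theta_1}-e^{a(\varphi(u+\theta_1)-\varphi(u))}\big)e^{-S}\,\pi_{0,0}(g_1)f\Big].$$
The first factor has modulus at most $e^{8\theta^*}$. Suppose that $\theta^*\le R/4$. Then this factor vanishes for $|u|\le3R/4$, while $S\ge\tau^2R^2/4$ for $|u|>3R/4$. As $\pi_{0,0}$ is unitary and $\theta^*$ has Gaussian tails, we conclude that
$$\|S_1-S_0\|\le\E\Big[e^{8\theta^*}\big(\one_{\{\theta^*>R/4\}}+e^{-\tau^2R^2/4}\big)\Big]\le Ce^{-ct^{3/5}}.$$
The Dyson series now gives
$$\|e^{it'S_1}\|\le e^{16R}\exp\big(te^{16R}\|S_1-S_0\|\big)\le Ce^{16\sqrt t}.\qedhere$$
\end{proof}

\begin{lem}\label{large}
Let $t$ be large and $\eps=t^{-1/5}$. Then $\|e_t-e_t*\phi_\eps\|_1\le e^{C\sqrt t}$.
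\end{lem}

\begin{proof}
Let $\mathcal H\subset L^2(G)$ be the subspace of functions whose Fourier transform in $z$ vanishes for $|\tau|<\eps$. It is invariant under $\pi_l$. Induction in stages through the abelian normal subgroup $\{\theta=y=0\}$ decomposes $\pi_l$ into the representations induced from the characters of this subgroup. A character with $\tau\ne0$ is conjugate to $e^{i\tau z+i\sigma w}$, which induces $\pi_{\tau,\sigma}$. So $\mathcal H$ is a direct integral of representations equivalent to $\pi_{\tau,\sigma}$ with $|\tau|\ge\eps$.

Consider left convolution with the matrix $\varrho h$ as an operator $S$ on $\mathcal H\otimes\C^{\dim\varrho}$. It is upper triangular, and its norm is bounded independently of $t$. Lemma \ref{twist} applies to its diagonal entries. The Dyson series for $e^{it'S}$ with respect to the diagonal part has at most $\dim\varrho$ non-zero terms. Therefore
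\begin{equation}\label{matrix}
\|e^{it'S}\|\le e^{C\sqrt t}\qquad(0\le t'\le t).
\end{equation}

Put $f=h-h*\phi_\eps\in\mathcal H$. The entries of $\varrho$ are polynomials in $z$ of degree at most $8$. Hence the entries of $\varrho f$ lie in $\mathcal H$, and $\|\varrho f\|_2\le C\eps^{-8}$. Since $\varrho\cdot(f_1*f_2)=(\varrho f_1)*(\varrho f_2)$, the columns of $\varrho\cdot(e_{t'}*f)$ are obtained by applying $e^{it'S}$ to the columns of $\varrho f$. By \eqref{rho} and \eqref{matrix},
$$\|e_{t'}*f\|_1\le C\|\varrho\cdot(e_{t'}*f)\|_2\le C\eps^{-8}e^{C\sqrt t}.$$
The lemma follows from the identity
$$e_t-e_t*\phi_\eps=\delta-\phi_\eps+i\int_0^te_{t'}*f\,dt' .\qedhere$$
\end{proof}

\subsection{The growth theorem}

\begin{thm}\label{thm growth}
Let $1\le p<\infty$, $p\neq2$. There are $c,C>0$, with $C$ independent of $p$, such that for all sufficiently large $T$
$$\exp\Big(\frac{cT}{\log T}\Big)\le\big\|\exp(\pm iTe^{-\Delta})\big\|_{L^p\to L^p}\le\exp\Big(\frac{CT\log\log T}{\log T}\Big).$$
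\end{thm}

\begin{proof}
By complex conjugation it suffices to take the upper sign. The operator norm is at most $\|e_T\|_1$, so the upper bound follows from Lemmas \ref{small} and \ref{large}.

For the lower bound take $E$ from Proposition \ref{packet} with $\beta=\log2$. Put
$$M(\lambda)=\exp(iTe^{-\lambda}),\qquad t=Te^{-E}\in[T/2,T],\qquad b=e^{it(1+E)}.$$
Taylor's formula for $e^{-\lambda}$ at $E$ gives
$$|M(\lambda)-be^{-it\lambda}|\le\min\big(2,\tfrac12T(\lambda-E)^2\big)\le\sqrt T\,|\lambda-E|\qquad(\lambda\ge0).$$
Thus \eqref{close} holds with $\eps=0$, and $1\le e^{-cT/\log T}\|M\|_*$. Finally $\|M\|_*\le\|M\|_{\M_p}$ by Lemma \ref{transfer}.
\end{proof}

\begin{cor}\label{cor suff}
\begin{enumerate}
\item There is a $c_2>0$ with the following property. If $F\in C^\infty(\R/2\pi\Z)$ satisfies
$$\sup|F^{(k)}|\le\Big(c_2\,\frac{k\log k}{\log\log k}\Big)^k$$
for all large $k$, then $F(e^{-\lambda})$ is an $L^p$-multiplier for every $p$.
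\item There is a function which is an $L^p$-multiplier for every $p$, vanishes at infinity, and is analytic at no point of $(0,\infty)$. In particular, $\Delta$ is not of holomorphic $L^p$-type.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Let $a_n$ be the Fourier coefficients of $F$, and let $C$ be the constant of Theorem \ref{thm growth}. For large $|n|$ put $k=\lceil(C+1)|n|\log\log|n|/\log|n|\rceil$. Then $k\log k/\log\log k\le2(C+1)|n|$. Hence
$$|a_n|\le|n|^{-k}\sup|F^{(k)}|\le e^{-k}$$
if $c_2\le(2e(C+1))^{-1}$. So $\sum_na_n\exp(ine^{-\Delta})$ converges in operator norm on $L^p(G)$.

(2) The series $P(\zeta)=\sum_{j\ge1}\exp(-2^j/\sqrt j)\,\zeta^{2^j}$ has radius of convergence $1$ and converges uniformly on the closed disc. By Hadamard's gap theorem it has no continuation across any arc of the unit circle, so its boundary function is nowhere analytic. By Theorem \ref{thm growth}, the function $e^{-\lambda}P(\exp(ie^{-\lambda}))$ is a multiplier for every $p$.
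\end{proof}

\begin{rem}
The central factor $\exp(\R W)$ was needed only for the translations in Lemma \ref{fbi}. With the variable $w$ omitted, the same proofs give Theorem \ref{thm growth} for the five-dimensional group with Lie algebra spanned by $A,X,Y,V,Z$. We have not determined whether the factor $\log\log T$ can be removed, nor which other groups and Laplacians show the same behavior.
\end{rem}

\end{document}
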